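\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{con}[thm]{Convention}

\newenvironment{pf}{\noindent{\em Proof: }}{\qed \medskip}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Sd}{\mathcal{S}_d}
\newcommand{\kb}{\bar k}

\begin{document}
\pagestyle{plain}

\title[Two-torsion in class groups of plane curves]{Two-torsion in class groups of plane curves via counts of symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the smooth plane curves of degree $d$ over any fixed finite field of odd characteristic. We prove that, as $d$ grows, the average size of the $2$-torsion of their class groups tends to $2$ for even $d$ and to $3$ for odd $d$. This establishes the first Cohen--Lenstra moment at the prime $2$ for a family of unbounded gonality, without any assumption on the size of the field. We also find, for each $h$, the average number of rational theta characteristics with $h$ sections. The main step is a Bertini theorem for determinants of symmetric matrices of growing size.
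\end{abstract}

\maketitle

\section{Introduction}
The class group of a smooth projective curve $C$ over $\F_q$ is the group of rational points of its Jacobian. The heuristics of Cohen--Lenstra \cite{CL}, carried over to function fields by Friedman--Washington \cite{FW}, predict that in a sufficiently general family of curves of growing genus, the $\ell$-torsion of the class group has two elements on average. In this article we will determine this average for $\ell=2$ and the family of smooth plane curves of degree $d$, over every finite field of odd characteristic. The limit is $2$ for even $d$. For odd $d$ the monodromy preserves a theta characteristic \cite{Bmon}, which changes the prediction to $3$, and this is the limit that we find.

If the genus is fixed and $q$ tends to infinity, such averages follow from the monodromy, see Achter \cite{Achter}. For fixed $q$, the results we know of concern covers of bounded degree of a fixed curve. Datskovsky--Wright \cite{DW} treat $3$-torsion for double covers. Landesman--Levy \cite{LL}, building on Ellenberg--Venkatesh--Westerland \cite{EVW}, obtain each moment of odd order for hyperelliptic curves when $q$ is large enough. A survey is found in \cite{Ell}. Smooth plane curves have gonality at least $d-1$ and are not covered by these results. Their class groups were studied experimentally by Cais--Ellenberg--Zureick-Brown \cite{CEZB}, who also showed that in characteristic $2$ and odd degree almost all class numbers are even, see also \cite{CST}. For odd $q$, we are not aware of an earlier proof even that the average size of the $2$-torsion is bounded.

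The results are stated in Sections \ref{sec-class} and \ref{sec-theta}. A curve over a finite field has as many rational theta characteristics as rational $2$-torsion points, and a theta characteristic on a plane curve is the cokernel of a symmetric matrix of forms. In Section \ref{sec-counts} this turns our problem into a count of matrices, and in Section \ref{sec-types} we show that most shapes of matrices can be neglected. Counting $2$-torsion by symmetric matrices goes back to Bhargava \cite{Bh}, Bhargava--Gross \cite{BG} and Ho--Shankar--Varma \cite{HSV}, where the size of the matrices is fixed and the entries grow. In our case the entries have degree at most three and it is the size that grows.

We then have to remove the matrices whose determinant is singular. As in Poonen's Bertini theorem \cite{Poonen}, we sort the singular points by their degree, see Section \ref{sec-sieve}. Points of low degree are handled in Sections \ref{sec-linear} and \ref{sec-small} by inclusion and exclusion of linear spaces of matrices, in the spirit of the method of moments for random symmetric matrices, compare \cite{Wood}. At points of high degree Poonen perturbs the equation by $p$th powers, and our entries leave no room for this. Instead we use that the Frobenius conjugates of a singular point are singular too. This places the matrix on a variety whose codimension outweighs its degree, see Sections \ref{sec-conj} to \ref{sec-one}. The use of Frobenius to produce extra equations is familiar from the work of St\"ohr--Voloch \cite{SV}.

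\section{Class groups of smooth plane curves} \label{sec-class}
Throughout, $k$ is a finite field with an odd number $q$ of elements. Fix two finite sets $T_1 \subseteq T$ of closed points of $\Pb^2_k$, possibly empty. Let $\Sd$ be the set of smooth curves $C \subset \Pb^2_k$ of degree $d$ such that $C \cap T=T_1$, and let $J_C$ be the Jacobian of $C$.

\begin{thm} \label{thm-main}
As $d \to \infty$,
$$\frac{1}{\abs{\Sd}} \sum_{C \in \Sd} \abs{J_C(k)[2]} \longrightarrow \begin{cases} 2 & \text{for even } d;\\ 3 & \text{for odd } d. \end{cases}$$
\end{thm}

In particular, the curves whose class group has $2$-rank at least $r \geq 1$ have upper density at most $1/(2^r-1)$ in even degree and $2/(2^r-1)$ in odd degree. The limits do not depend upon $T$ and $T_1$, so they hold for instance among the curves without rational points. We do not obtain the higher moments.

\section{Theta characteristics and symmetric determinants} \label{sec-theta}
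A \emph{theta characteristic} on $C$ will mean an isomorphism class of line bundles $\theta$, defined over $k$, with $\theta^{\otimes 2} \cong \omega_C$.

\begin{thm} \label{thm-theta}
For each $h \geq 0$, the average over $\Sd$ of the number of theta characteristics with $h^0(\theta)=h$ tends, as $d \to \infty$, to
$$a_h:=\prod_{i \geq 1}(1-q^{1-2i}) \cdot \prod_{j=1}^h \frac{q}{q^j-1}.$$
\end{thm}

The numbers $a_h/2$ form the distribution that Poonen--Rains \cite{PR} found for the dimension of the intersection of two random maximal isotropic subspaces. This agrees with Mumford's description \cite{Mum} of $H^0(\theta)$ as such an intersection.

Theta characteristics without sections correspond to equivalence classes of presentations of $C$ as the determinant of a symmetric matrix of linear forms over $k$, see \cite{Bdet} and \cite{II}. The average number of such presentations thus tends to $a_0<1$, and a positive proportion of smooth plane curves have none.

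Let $V_{h,n}$ be the space of symmetric matrices of ternary forms over $k$ with an upper left $h \times h$ block of cubic forms, a lower right $n \times n$ block of linear forms, and quadratic forms elsewhere. For a closed point $P$ put $Q_P:=q^{\deg P}$, and let $\alpha_P$ be $1-Q_P^{-3}$ if $P \notin T$, $1-Q_P^{-1}$ if $P \in T \setminus T_1$, and $Q_P^{-1}-Q_P^{-3}$ if $P \in T_1$.

\begin{thm} \label{thm-bertini}
Fix $h \geq 0$. The proportion of $M \in V_{h,n}$ for which $\det M$ defines a curve in $\mathcal S_{n+3h}$ tends, as $n \to \infty$, to
$$\prod_P \alpha_P \cdot \prod_{i \geq 2} \zeta_{\Pb^2}(2i-1)^{-1}.$$
\end{thm}

\section{Preliminaries}
\begin{ntn}
For $Q \geq 3$ and $0 \leq r \leq \infty$ put $\eta_r(Q):=\prod_{i=1}^r(1-Q^{-i})$, and abbreviate $\eta_r:=\eta_r(q)$. Put also $c(Q):=\prod_{i\geq 1}(1-Q^{1-2i})=\prod_{i \geq 1}(1+Q^{-i})^{-1}$.
\end{ntn}

We have $\eta_r(Q) \geq 1/2$. The number of $r$-dimensional subspaces of $\F_Q^{\nu}$ lies between $Q^{r(\nu-r)}$ and $2Q^{r(\nu-r)}$, and it is asymptotic to $Q^{r(\nu-r)}/\eta_r(Q)$ as $\nu \to \infty$. We will use two identities of Euler and the Durfee rectangle identity (see \cite[Ch.~2]{Andrews}), which give, for any $m \geq 0$,
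\begin{equation} \label{eq-euler}
\sum_{r \geq 0} \frac{(-Q)^{-r}}{\eta_r(Q)}=c(Q), \qquad \sum_{h \geq 0} \frac{q^{-\binom h2}}{\eta_h}=\frac{2}{c(q)}, \qquad \sum_{\gamma \geq 0} \frac{q^{-\gamma(\gamma+m)}}{\eta_{\gamma}\eta_{\gamma+m}}=\frac{1}{\eta_{\infty}}.
\end{equation}

\begin{con}
We write $\sigma$ for the $q$th power map, acting coordinatewise on vectors over $\kb$. A geometric point $p$ and its conjugates are always placed in one of the three standard affine charts. We call the affine coordinates $x,y$ and identify $p$ with the vector $(x,y,1)$. The partial derivatives of a matrix $M$ are denoted by $M_x$ and $M_y$.
\end{con}

By Moore's determinant, the vectors $v,\sigma v,\ldots,\sigma^{j-1}v$ are linearly independent precisely if the coordinates of $v$ span a $k$-vector space of dimension at least $j$.

\begin{lem} \label{lem-sing}
Let $M$ be a symmetric matrix of forms. Then $\det M$ and its derivatives vanish at $p$ precisely if either $\dim \ker M(p) \geq 2$, or $\ker M(p)$ is spanned by a vector $v \neq 0$ with $v^TM_x(p)v=v^TM_y(p)v=0$.
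\end{lem}
\begin{pf}
We have $d(\det M)=\mathrm{Tr}(\mathrm{adj}(M)\,dM)$. The adjugate of $M(p)$ is zero in corank at least two, and a nonzero multiple of $vv^T$ in corank one.
\end{pf}

In this situation we say that $M$ is \emph{singular} at $p$.

\begin{lem}[Atiyah \cite{Atiyah}] \label{lem-atiyah}
The number of theta characteristics on $C \in \Sd$ is $\abs{J_C(k)[2]}$.
\end{lem}
\begin{pf}
Over $\kb$ they form a torsor under $J_C(\kb)[2]$, and invariant line bundles descend to $k$. It thus suffices to find a fixed point of Frobenius. Choose an origin $\theta_0$, so that Frobenius acts by $u \mapsto Fu+b$. It preserves the function $h^0(\theta_0+u)+h^0(\theta_0) \bmod 2$, which is a quadratic form refining the Weil pairing \cite{Mum}. It follows that $b$ is orthogonal to $\ker(F-1)$, and hence lies in the image of $F-1$.
\end{pf}

Finally, put $N:=d(d+3)/2$. By \cite[Thm.~1.2]{Poonen}, the proportion of forms of degree $d$ that define a curve in $\Sd$ tends to $\prod_P \alpha_P>0$, that is,
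\begin{equation} \label{eq-poonen}
\abs{\Sd} \sim \frac{q^N}{1-q^{-1}} \prod_P \alpha_P.
\end{equation}

\section{Counts of theta characteristics} \label{sec-counts}
\begin{dfn}
A \emph{type} is a finite sequence $e=(e_1 \geq e_2 \geq \ldots)$ of odd integers, possibly negative, with sum $d$. The types $[3^h,1^n]$, with $h$ threes and $n=d-3h$ ones, are called \emph{standard}. Put $\Ll_e:=\bigoplus_i \Oo((e_i-3)/2)$ and $G_e:=\mathrm{Aut}(\Ll_e)$. Let $V_e$ be the space of symmetric maps $M:\Ll_e^{\vee}(-3) \to \Ll_e$ without nonzero constant entries. Thus $M_{ij}$ has degree $(e_i+e_j)/2$ and vanishes if $e_i+e_j \leq 0$.
\end{dfn}

We use the following result of Beauville, which holds over any field of characteristic different from $2$, see \cite[Thm.~B and Cor.~2.4]{Bdet}. The minimal resolution of a theta characteristic on a smooth plane curve $C$ of degree $d$ can be given by a matrix $M \in V_e$, for a unique type $e$, and $\det M$ is then an equation of $C$. Conversely, if $M \in V_e$ and $\det M$ defines a smooth curve, then the cokernel of $M$ is a theta characteristic on it. For the standard type $[3^h,1^n]$ we have $V_e=V_{h,n}$ and $h^0(\theta)=h$.

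\begin{ntn}
Let $\Theta_e$ be the number of pairs $(C,\theta)$ of type $e$ with $C \in \Sd$. Let $b_e$ be the dimension of the space of alternating maps $\Ll_e \to \Ll_e^{\vee}(-3)$.
\end{ntn}

\begin{lem} \label{lem-mass}
We have $\Theta_e \leq 2q^{b_e}\abs{V_e}/\abs{G_e}$. If $e$ is standard, then $\abs{G_e} \cdot \Theta_e$ is the number of $M \in V_e$ for which $\det M$ defines a curve in $\Sd$.
\end{lem}
\begin{pf}
The matrices that give a fixed pair form a union of orbits for the action $M \mapsto gMg^T$. An element $g$ of the stabilizer of $M$ acts on $\theta$ by a scalar $\lambda$, so $g=\lambda(1+Mu)$ with $u:\Ll_e \to \Ll_e^{\vee}(-3)$, and $\lambda^2(1+Mu)(1+Mu^T)=1$. The entries of $M$ lie in the irrelevant ideal $\mathfrak m$, and hence $\lambda^2=1$ and $u+u^T+uMu^T=0$. If two solutions $u,u'$ have a symmetric difference $w$, then $-2w=wMu^T+u'Mw$. The entries of $w$ then lie in every power of $\mathfrak m$, so $w=0$. The stabilizer therefore has at most $2q^{b_e}$ elements, which gives the inequality.

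If $e$ is standard there are no nonzero maps $u$, so an endomorphism of $\Ll_e$ that preserves the image of $M$ is a scalar. If $M$ and $M'$ give the same pair, then $gM=M'g'$ with $g,g'$ invertible. Transposing, we find $g'^TgM=Mg^Tg'$, so $g'^Tg$ is a scalar and $M'$ is a multiple of $gMg^T$. The matrices giving the pair thus form one orbit of $G_e \times k^*$, with stabilizer $\{(\lambda,\lambda^{-2})\}$.
\end{pf}

The next lemma will be proved in Section \ref{sec-types}.

\begin{lem} \label{lem-types}
We have $\Theta_{[3^h,1^n]} \leq 8q^{N-\binom h2}$. The sum of $\Theta_e$ over the non-standard types $e \neq [d]$ is $o(q^N)$ as $d \to \infty$.
\end{lem}

Let us deduce Theorems \ref{thm-main} and \ref{thm-theta} from this lemma and Theorem \ref{thm-bertini}. For $e=[3^h,1^n]$ we have $\dim V_e=5h(h+1)+6hn+3n(n+1)/2$ and $\abs{G_e}=q^{h^2+n^2+3hn}\eta_h\eta_n$, so that $\abs{V_e}/\abs{G_e}=q^{N-\binom h2}/(\eta_h\eta_n)$. Moreover,
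$$\prod_{i \geq 2}\zeta_{\Pb^2}(2i-1)^{-1}=\prod_{i \geq 2}(1-q^{1-2i})(1-q^{2-2i})(1-q^{3-2i})=\frac{\eta_{\infty}\,c(q)}{1-q^{-1}}.$$
Together with Lemma \ref{lem-mass} and equation \eqref{eq-poonen}, Theorem \ref{thm-bertini} gives, for fixed $h$,
$$\frac{\Theta_{[3^h,1^n]}}{\abs{\Sd}} \longrightarrow \frac{c(q)\,q^{-\binom h2}}{\eta_h}=a_h.$$
The type $[d]$ occurs only for odd $d$, and then once on each curve, as $\Oo_C((d-3)/2)$. This bundle has $(d^2-1)/8$ independent sections, so Theorem \ref{thm-theta} follows from Lemma \ref{lem-types}. By dominated convergence and \eqref{eq-euler}, the standard types together contribute $\sum_h a_h=2$ to the average number of theta characteristics. Theorem \ref{thm-main} now follows from Lemma \ref{lem-atiyah}.

\section{The non-standard types} \label{sec-types}
Fix a type $e$ with $\Theta_e \neq 0$ and write $e_1=2t+1$. Let $\beta_a$ be the number of $i$ with $e_i=a$, and for $j \in \mathbb Z$ put
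$$m_j:=\sum_{a>2\abs{j}}(\beta_a-\beta_{-a}), \quad \text{so that} \quad d=\sum_j m_j.$$

\begin{lem} \label{lem-shape}
We have $\abs{e_i} \leq 2t+1$ for all $i$, and $m_j \geq 1$ for $\abs j \leq t$. If $e \neq [d]$ then $m_0 \geq 2$. If $t \leq 1$ then all $e_i$ lie in $\{3,1,-1\}$.
\end{lem}
\begin{pf}
Let $a>0$ be odd, put $I:=\{i:e_i \leq -a\}$ and $J:=\{i:e_i>a\}$, and suppose that $I \neq \emptyset$. All the statements follow if we show that $\abs J \geq \abs I+2$. The columns of $M \in V_e$ indexed by $I$ vanish outside the rows indexed by $J$. If $\abs J \leq \abs I+1$, their $\abs I \times \abs I$ minors generate a proper homogeneous ideal of height at most two \cite{EN}. There is then a point $p$ and a vector $v \neq 0$ supported on $I$ with $M(p)v=0$. Since $v^TMv$ vanishes identically, every $M \in V_e$ is singular somewhere, by Lemma \ref{lem-sing}.
\end{pf}

Write $m_j=1+x_j$ for $\abs j \leq t$, and $x:=x_1+\ldots+x_t$. Define
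$$\kappa(e):=N-\dim V_e-b_e+\dim \mathrm{End}(\Ll_e).$$

\begin{lem} \label{lem-codim}
If $t \geq 1$ then $\kappa(e) \geq (t-1)x_0+\binom{x+1}{2}+\sum_{a>0}\beta_a\beta_{-a}$.
\end{lem}
\begin{pf}
Counting the coefficients of each entry gives
$$\kappa(e)=\sum_{i<j}\Bigl(\frac{e_ie_j}{2}-\frac32\,\mathrm{sgn}(e_ie_j)\min(\abs{e_i},\abs{e_j})+\delta_{e_i,e_j}\Bigr)+\sum_{e_i<0}\binom{\abs{e_i}-1}{2}.$$
For odd $a \geq b>0$ put $\varphi(a,b)=\varphi(b,a):=b(a-3)/2+\delta_{a,b}$, and put $n_a:=\beta_a-\beta_{-a}$. Collecting terms we find
$$2\Bigl(\kappa(e)-\sum_{a>0}\beta_a\beta_{-a}\Bigr)=\sum_{a,b}n_an_b\,\varphi(a,b)-\sum_a n_a\,\varphi(a,a).$$
Now $\varphi(2u+1,2v+1)$ is the number of pairs $(i,j)$ with $\abs i \leq u$, $\abs j \leq v$ and $i+j \geq 2$, and $\varphi(2u+1,2u+1)=\sum_{j=1}^u(4j-3)$. The right hand side is therefore
$$\sum_{i+j \geq 2}m_im_j-\sum_{j \geq 1}(4j-3)m_j.$$
Expand this in the $x_j \geq 0$. The constant term is zero. The coefficient of $x_0$ is $2(t-1)$, and that of $x_j$ for $1 \leq j \leq t$ is at least $2(t+j-1)-(4j-3) \geq 1$. The quadratic part is at least $x^2$.
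\end{pf}

We can now prove Lemma \ref{lem-types}. By Lemma \ref{lem-mass}, $\Theta_e \leq 2q^{N-\kappa(e)}/\prod_a \eta_{\beta_a}$. If $t=0$ then $e=[1^d]$ and $\kappa(e)=0$, so assume that $t \geq 1$. The sequence $(m_j)$ determines $t$ and all $\beta_a-\beta_{-a}$. The type is then determined by the $t+1$ numbers $\min(\beta_a,\beta_{-a})$. Summing over these with the third identity in \eqref{eq-euler}, we see that the types with a given sequence $(m_j)$ contribute at most
\begin{equation} \label{eq-contr}
2^{t+2}\,q^{N-(t-1)x_0-\binom{x+1}{2}}.
\end{equation}

Consider first $t \geq 2$ and $e \neq [d]$, so that $x_0 \geq 1$. There are at most $t^x$ sequences with given $(t,x_0,x)$. The series
$$\sum_{t \geq 2}\,\sum_{x_0 \geq 1}\,\sum_{x \geq 0} t^x\,2^{t+2}\,q^{-(t-1)x_0-\binom{x+1}{2}}$$
converges, because $q \geq 3$ and $\sum_x t^xq^{-x^2/2}=\exp(O(\log^2 t))$. Each term belongs to the single degree $d=2t+1+x_0+2x$. The part belonging to $d$ therefore tends to zero.

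If $t=1$ then $e=[3^h,1^{d-3h+\gamma},(-1)^{\gamma}]$ and $x=h-1$. By \eqref{eq-contr}, the types with a given $h$ contribute at most $8q^{N-\binom h2}$. For fixed $h$, those with $\gamma \geq 1$ have $\kappa(e) \geq \gamma(d-3h+\gamma)$ and contribute $o(q^N)$. Dominated convergence finishes the proof.

\section{The sieve} \label{sec-sieve}
The rest of the article is devoted to Theorem \ref{thm-bertini}. From now on $h$ is fixed, $M$ is a uniformly random element of $V_{h,n}$, and $n$ is large. Implied constants may depend upon $q$ and $h$. Put $\nu:=n+h$ and $L:=\lfloor n^{1/3} \rfloor$.

\begin{lem} \label{lem-small}
At each of finitely many closed points $P$, impose either that $\det M$ does not vanish, or that it vanishes and $M$ is not singular. The probability that all these conditions hold tends to a product over the points. With $Q=Q_P$, the factor is $c(Q)$ in the first case and $c(Q)(1-Q^{-2})/(Q-1)$ in the second.
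\end{lem}

\begin{lem} \label{lem-medium}
The probability that $M$ is singular at a point of degree greater than $D$ and at most $L$ is $O(q^{-D})+o(1)$.
\end{lem}

\begin{lem} \label{lem-large}
The probability that $M$ is singular at a point of degree greater than $L$ is $o(1)$.
\end{lem}

Let $D$ be at least the degree of every point of $T$. By Lemma \ref{lem-small}, the probability that $\det M$ behaves as required at all points of degree at most $D$ tends to
$$\prod_{\deg P \leq D}\frac{\alpha_P\,c(Q_P)}{1-Q_P^{-1}}=\prod_{\deg P \leq D}\Bigl(\alpha_P\prod_{i \geq 2}(1-Q_P^{1-2i})\Bigr).$$
Letting $D \to \infty$ and using the other two lemmas, we obtain Theorem \ref{thm-bertini}.

\section{Linear conditions} \label{sec-linear}
\begin{ntn}
Write $v=(v',v'') \in \kb^h \oplus \kb^n$. For a subspace $W \subseteq k^n$ put $E_W:=(k^3 \otimes W) \oplus (k^6 \otimes k^h)$. For a point $p$ put $[p,v]:=(p \otimes v'',\,p^{(2)} \otimes v')$, where $p^{(2)}$ is the vector of quadratic monomials in $p$. The last $n$ rows of $M$ define a linear map $\tilde M:E_{k^n} \to k^n$ such that $\tilde M[p,v]=(M(p)v)''$.
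\end{ntn}

If $\dim W=j$ and $R \subseteq E_W$ is a subspace, then
\begin{equation} \label{eq-rows}
\mathrm{Prob}(\tilde MR=0) \leq q^{-(n-j)\dim R}.
\end{equation}
Indeed, using $\mathrm{GL}_n(k)$ we may assume that $W$ is spanned by the first $j$ basis vectors, and the last $n-j$ rows are then independent uniformly random functionals on $E_W$.

\begin{dfn}
We call $M$ \emph{regular} if $\dim(E_W \cap \ker \tilde M) \leq \dim W$ for all $W \subseteq k^n$ of dimension at most $2L$.
\end{dfn}

There are at most $q^{jn}$ subspaces $W$ of dimension $j$, and for $j \leq 2L$ each $E_W$ has $q^{O(L^2)}$ subspaces of dimension $j+1$. By \eqref{eq-rows},
\begin{equation} \label{eq-regular}
\mathrm{Prob}(M \text{ is not regular}) \leq q^{-n+O(L^2)}.
\end{equation}

\begin{dfn}
A \emph{configuration} is a finite $\sigma$-stable set of pairs $(p_i,K_i)$, where the $p_i$ are distinct geometric points and the $K_i \subseteq \kb^{\nu}$ are nonzero subspaces. Its \emph{weight} is $\sum_i \dim K_i$. It is \emph{free} if the map $\bigoplus_i K_i \to \kb^n$, $(v_i) \mapsto \sum v_i''$, is injective. It is \emph{killed} by $M$ if $M(p_i)K_i=0$ for all $i$.
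\end{dfn}

The spaces $\sum_i K_i''$ and $\sum_i [p_i,K_i]$ are $\sigma$-stable, so they descend to subspaces $W \subseteq k^n$ and $R \subseteq E_W$. If $M$ kills the configuration then $\tilde MR=0$.

\begin{lem} \label{lem-nonfree}
If the configuration is not free then $\dim R>\dim W$.
\end{lem}
\begin{pf}
Work over $\kb$. A linear form $l$ gives a map $\pi_l:R \to W$ with $\pi_l[p,v]=l(p)v''$. Choose $l$ nonzero at all $p_i$, so that $\pi_l$ is surjective, and suppose that it is bijective. Then each $K_i \to K_i''$ is injective, and $\pi_{l'}\pi_l^{-1}$ acts on $K_i''$ by the scalar $l'(p_i)/l(p_i)$. For general $l'$ these scalars are distinct, so the sum of the $K_i''$ is direct.
\end{pf}

\begin{lem} \label{lem-regular}
Let $M$ be regular. Every configuration of weight at most $2L$ killed by $M$ is free. If $p$ has degree greater than $L$ and $0 \neq v \in \ker M(p)$, then the coordinates of $v''$ span a $k$-vector space of dimension greater than $L$.
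\end{lem}
\begin{pf}
By Lemma \ref{lem-nonfree}, a configuration killed by $M$ is free as soon as $\dim W \leq 2L$. This gives the first statement. For the second, take the configuration spanned by the conjugates of $(p,v)$. The dimension in question is $\dim W$. If it were at most $L$, the configuration would be free, and $\deg p \leq \dim W \leq L$.
\end{pf}

\begin{lem} \label{lem-free}
Let $(p_i,K_i)$ be a free configuration and put $r_i:=\dim K_i$. The matrices killing it form a subspace of codimension $\sum_i (r_i\nu-\binom{r_i}{2})$. Given $0 \neq v_i \in K_i$, the functionals $v_i^TM_x(p_i)v_i$ and $v_i^TM_y(p_i)v_i$ are linearly independent over $\kb$ on this subspace.
\end{lem}
\begin{pf}
We may work over $\kb$. Choose a basis of each $K_i$ containing $v_i$, and let $u_1,u_2,\ldots$ be all these vectors. Extend $u_1'',u_2'',\ldots$ by vectors $w_1,w_2,\ldots$ to a basis of $\kb^n$. The $u_a$, the $w_b$ and a basis of $\kb^h$ together form a basis of $\kb^{\nu}$. For $u_a \in K_i$, pair $M(p_i)u_a$ with this basis. After removing the $\binom{r_i}{2}$ repetitions due to symmetry, we get the stated number of functionals.

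These functionals and the derivative functionals can be given arbitrary values. First choose the quadratic block so as to prescribe the pairings with $\kb^h$. Then write the linear block in the new basis of $\kb^n$. Each remaining functional involves one of its entries, and what is asked of an entry is its values at no more than two distinct points, or its value and derivatives at one point. A linear form can fulfil this.
\end{pf}

\section{Points of small degree} \label{sec-small}
\subsection{Proof of Lemma \ref{lem-small}}
For each of the given closed points $P$ choose a geometric point $p$ over it, and regard $\ker M(p)$ as a subspace of $\F_Q^{\nu}$. Call a line $\langle v \rangle \subseteq \ker M(p)$ \emph{transversal} if $v^TM_x(p)v$ and $v^TM_y(p)v$ are not both zero. Put
\begin{align*}
X_{P,r}&:=Q^{\binom r2} \cdot \#\{K \subseteq \ker M(p):\dim K=r\},\\
Y_{P,r}&:=Q^{\binom{r-1}{2}} \cdot \#\{l \subseteq K \subseteq \ker M(p):\dim K=r,\ l \text{ transversal}\}.
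\end{align*}
By M\"obius inversion in the lattice of subspaces, the indicator functions of the two conditions are $\sum_{r \geq 0}(-1)^rX_{P,r}$ and $\sum_{r \geq 1}(-1)^{r-1}Y_{P,r}$.

Consider a product over $P$ of one factor $X_{P,r_P}$ or $Y_{P,r_P}$ each, with the $r_P$ fixed. Its expectation is a sum over configurations of the fixed weight $J=\sum r_P\deg P$. Boundedly many of these have a given space $W$. By Lemma \ref{lem-nonfree} and \eqref{eq-rows}, the non-free ones contribute $O(q^{-n})$. They have $\dim W<J$, so they also form a proportion $O(q^{-n})$ of all the configurations. By Lemma \ref{lem-free}, the expectation therefore tends to the corresponding product of the numbers
$$x_{P,r}:=\frac{Q^{\binom r2}Q^{r(\nu-r)}Q^{-r\nu+\binom r2}}{\eta_r(Q)}=\frac{Q^{-r}}{\eta_r(Q)},$$
$$y_{P,r}:=Q^{1-r}\,\frac{Q^r-1}{Q-1}\,(1-Q^{-2})\,x_{P,r}=\frac{1-Q^{-2}}{Q-1}\,x_{P,r-1}.$$
By \eqref{eq-euler}, their alternating sums are the factors in the lemma.

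To justify summing over $r$, truncate both indicator functions at $r \leq \rho$, where $\rho \geq 1$. Nothing changes if the corank $c$ of $M(p)$ is at most $\rho$. Otherwise both indicators vanish. For $r \leq c$, the number $X_{P,r}$ lies between $Q^{rc-r(r+1)/2}$ and twice this, whence $\sum_{r \leq \rho}X_{P,r} \leq 3X_{P,\rho+1}$. Since $Y_{P,r} \leq 2X_{P,r}$, the error at $P$ is always at most $6X_{P,\rho+1}$. The error in the product is then at most $\prod_P(1+6X_{P,\rho+1})-1$. Its expectation tends to $\prod_P(1+6x_{P,\rho+1})-1$, which tends to zero as $\rho \to \infty$. \qed

\subsection{Proof of Lemma \ref{lem-medium}}
By \eqref{eq-regular} we may assume that $M$ is regular. Suppose that it is singular at $P$, with $\deg P \leq L$. Then $\ker M(p) \subseteq \F_Q^{\nu}$ contains a plane or a non-transversal line, and the conjugates of this subspace form a free configuration by Lemma \ref{lem-regular}. By Lemma \ref{lem-free} this has probability at most
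$$2Q^{2(\nu-2)}Q^{-2\nu+1}+2Q^{\nu-1}Q^{-\nu-2}=4Q^{-3}.$$
There are $O(q^{2j})$ closed points of degree $j$, and the lemma follows. \qed

\section{Conjugate equations} \label{sec-conj}
We will use polynomials over $\kb$ in three groups of variables, $z \in \Ab^w$, $p \in \Ab^2$ and $t \in \Ab^e$. The variables $z$ will be coefficients of $M$, and only they will take their values in $k$.

\begin{dfn}
For a polynomial $f$, let $f^{(i)}$ be obtained by applying $\sigma^i$ to its coefficients and raising the variables $p$ and $t$, but not $z$, to the power $q^i$.
\end{dfn}

At a point with $z \in k^w$ we have $f^{(i)}=\sigma^i(f)$, and the gradient of $f^{(i)}$ with respect to $z$ is $\sigma^i$ of that of $f$. The degree in $z$ is unchanged, and the other two degrees are multiplied by $q^i$.

\begin{lem} \label{lem-bezout}
Let $f_1,\ldots,f_r$ be polynomials such that $f_j$ has degree at most $a_j$ in $z$, $b_j$ in $p$ and $c_j$ in $t$. Let $S$ be the set of $z \in k^w$ that lie in the projection of some component of codimension $r$ of their zero locus. For all $0<\xi,\mu \leq 1$,
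$$\frac{\abs S}{q^w} \leq \xi^{-2}\mu^{-e}\prod_{j=1}^r\Bigl(\frac{a_j}{q}+b_j\xi+c_j\mu\Bigr).$$
\end{lem}
\begin{pf}
Work in $\Pb^w \times \Pb^2 \times \Pb^e$, with hyperplane classes $H,H',H''$, and write
$$\prod_{j}(a_jH+b_jH'+c_jH'')=\sum_{u,v}C_{uv}\,H^{r-u-v}H'^uH''^v.$$
Intersect the hypersurfaces one at a time, each time discarding the components contained in the next one. All components $Z$ of codimension $r$ appear in the final cycle. Since the hyperplane classes are nef, we get for $u \leq 2$ and $v \leq e$,
$$\sum_Z Z \cdot H^{w-r+u+v}H'^{2-u}H''^{e-v} \leq C_{uv}.$$
For each $Z$, a general fibre over its image in $\Pb^w$ has positive degree against some monomial $H'^{2-u}H''^{e-v}$. The image then has dimension $w-r+u+v$, and its degree is at most the corresponding term of this sum.

A variety over $\kb$ of dimension $j$ and degree $\Delta$ has at most $\Delta q^j$ points in $k^w$, as one sees by induction, slicing with the $q$ values of a non-constant coordinate. Hence $\abs S \leq \sum_{u \leq 2,\,v \leq e}C_{uv}\,q^{w-r+u+v}$. Multiplying each term by $\xi^{u-2}\mu^{v-e} \geq 1$ gives the result.
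\end{pf}

Suppose that some equations have linearly independent gradients with respect to $z$ at a common zero. Near this point their zero locus has the expected codimension and is smooth over the $p$-plane. The codimension thus remains the expected one if we add one nonzero equation in $p$ alone. This is how the lemma will be applied.

Lemma \ref{lem-large} is proved in the next two sections, one for each case of Lemma \ref{lem-sing}. In both we may assume that $M$ is regular and that $p$ lies in a fixed affine chart.

\section{Corank at least two} \label{sec-two}
In this section $m:=\lfloor L/2 \rfloor$.

\begin{lem} \label{lem-skew}
Let $p$ have degree greater than $L$. Let $u,v \in \kb^n$ be linearly independent, and assume that $w,\sigma w,\ldots,\sigma^Lw$ are linearly independent for every nonzero $w$ in their span. Then the $2m$ vectors $\sigma^i(p \otimes u)$ and $\sigma^i(p \otimes v)$, for $0 \leq i<m$, are linearly independent.
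\end{lem}
\begin{pf}
The skew polynomial ring $\kb[\tau]$, with $\tau a=a^q\tau$, acts on $\kb^n$ with $\tau$ acting as $\sigma$. Call $(\Phi,\Psi)$ a \emph{relation} if both have degree less than $m$ and $\Phi u+\Psi v=0$. A linear dependence gives a nonzero relation $(\Phi,\Psi)$ such that $(\Phi l,\Psi l)$ is also a relation when $l$ is either of the coordinates $x,y$ of $p$.

Let $(\Phi_0,\Psi_0)$ be a nonzero relation of minimal degree $D$. Then $D \geq 1$, and after a change of basis of the span of $u,v$ we have $\deg \Phi_0=D>\deg \Psi_0$. Every relation is a left multiple of this one. Otherwise division would leave a nonzero relation $(\Phi_1,\Psi_1)$ with $\deg \Phi_1<D \leq \deg \Psi_1<m$. The $\sigma^iu$ for $i<D$ and the $\sigma^jv$ for $j<\deg \Psi_1$ would then span a $\sigma$-stable space of dimension less than $L$ containing $u$, which is impossible.

By minimality, one of $\Phi_0,\Psi_0$ has a nonzero constant term. The rest of the argument is symmetric, so say that $\Psi_0$ has. In the domain $\kb[[\tau]]$ put $\Omega:=\Psi_0^{-1}\Phi_0=\sum \omega_i\tau^i$. Then $\Phi=\Psi\Omega$ and $\Phi l=\Psi l\Omega$. Since $\Psi \neq 0$, the series $\Omega$ commutes with $x$ and $y$. As $\deg p>L$, this forces $\omega_i=0$ for $0<i \leq L$. Hence $\Phi_0=\Psi_0\omega_0$ and $\Psi_0(\omega_0u+v)=0$, contrary to the assumption.
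\end{pf}

For $a$ among the last $n$ indices, let $M^a$ be $M$ with row and column $a$ deleted. It is uniformly random in $V_{h,n-1}$. If $\det M^a=0$, then $M^a$ has a kernel at a fixed closed point of degree $L$. By \eqref{eq-regular} and Lemmas \ref{lem-regular} and \ref{lem-free}, applied to $M^a$, this has probability $O(q^{-L})$. We may thus assume that $\det M^a \neq 0$ for all these $a$.

Suppose that $K=\ker M(p)$ has dimension $c \geq 2$ and that $\deg p>L$. By Lemma \ref{lem-regular} there is an index $a$, among the last $n$, such that the $a$th coordinate does not vanish on $K$. Fix $a$, $c$ and $M^a$, and let $z$ be the coefficients of row $a$. For each of the finitely many $z$ for which such a point $p$ exists, choose one.

Inside the hyperplane where the $a$th coordinate vanishes, choose a subspace $U$ of dimension $\nu-c$ that is complementary in $\kb^{\nu}$ to all the chosen $K$, and a vector $\epsilon \notin U$. Let $\epsilon_a$ be the $a$th basis vector. With respect to fixed bases, let $f$ be the determinant of the pairing given by $M$ between $U \oplus \langle \epsilon \rangle$ and $U \oplus \langle \epsilon_a \rangle$, and let $g$ be its determinant on $U \oplus \langle \epsilon_a \rangle$. These polynomials have degrees at most $1$ and $2$ in $z$, and at most $b:=3\nu$ in $p$. At each chosen $(z,p)$ the following vanish:
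$$\det M^a, \qquad f^{(i)},\ g^{(i)} \quad (0 \leq i<m).$$

Let $u,v \in K$ be congruent to $\epsilon,\epsilon_a$ modulo $U$, so that $u \neq 0$, $u_a=0$ and $v_a=1$. The form $M(p)$ is nondegenerate on $U$. Up to a nonzero factor, the differentials of $f$ and $g$ in a direction $\dot M$ are therefore $u^T\dot M(p)v$ and $v^T\dot M(p)v$. Take $\dot M=\epsilon_a\zeta^T+\zeta\epsilon_a^T$, where $\zeta$ is a vector of linear forms supported on the last $n$ indices. The differentials become $\zeta(p)^Tu$ and $2\zeta(p)^Tv$. By Lemma \ref{lem-regular}, we can apply Lemma \ref{lem-skew} to $u''$ and $v''$. It shows that the $f^{(i)}$ and $g^{(i)}$ have independent gradients with respect to $z$.

Apply Lemma \ref{lem-bezout} with $e=0$ and $\xi=q^{-m}/b$. The proportion of $z$ in question is at most
$$\xi^{-2} \cdot b\xi \cdot \prod_{i<m}\Bigl(\frac1q+q^{i-m}\Bigr)\Bigl(\frac2q+q^{i-m}\Bigr)=O\bigl(n^2(2/q)^m\bigr).$$
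After summing over $a$ and $c$ we get the probability $O(n^4(2/q)^m)=o(1)$.

\section{Corank one} \label{sec-one}
Here we will vary an $s \times s$ block of linear forms, where $s:=10A$ and $A:=\lfloor L/20 \rfloor$. It is easy to find $s$ conjugates that impose independent conditions on the block. To include $q=3$ we will need a few more.

\begin{dfn}
Call $p$ \emph{special} if the six points $\sigma^{jA}p$, for $0 \leq j \leq 5$, lie on a curve of degree two. Put $m:=10A$ if $p$ is special and $m:=11A$ otherwise.
\end{dfn}

The special points are the zeros of the Moore determinant $\Gamma$, with respect to $q^A$, of the six monomials of degree at most two in $x,y$. It is a nonzero polynomial of degree at most $4q^{5A}$.

\begin{dfn}
A point $p$ and a vector $\lambda \in \kb^s$ define $s+2$ functionals on the symmetric $s \times s$ matrices $Z$ of linear forms, namely the coordinates of $Z(p)\lambda$ together with $\lambda^TZ_x\lambda$ and $\lambda^TZ_y\lambda$. We call $\lambda$ \emph{good} for $p$ if the $m(s+2)$ functionals defined by $(\sigma^ip,\sigma^i\lambda)$, for $0 \leq i<m$, are linearly independent.
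\end{dfn}

The computation with conics in the next proof is the one that appears in the rigidity theory of complete bipartite frameworks, see Bolker--Roth \cite{BR}.

\begin{lem} \label{lem-good}
Every point $p$ of degree greater than $L$ has a good vector.
\end{lem}
\begin{pf}
Let the coordinates of $\lambda$ be a $k$-basis of the roots of $\sum_{j=0}^{10}X^{q^{jA}}$, and put $p_i:=\sigma^ip$ and $v_i:=\sigma^i\lambda$. The points $p_i$ for $i<m$ are distinct, and $v_0,\ldots,v_{s-1}$ is a basis. If $p$ is special, we write $Z$ in this basis and conclude as in Lemma \ref{lem-free}.

Otherwise, divide the indices $i<11A$ into their residue classes $I$ modulo $A$. The eleven vectors $v_i$ with $i \in I$ have sum zero and span a space $W_I$ of dimension ten, and $\kb^s=\bigoplus_I W_I$. The eleven points $p_i$ with $i \in I$ lie on no curve of degree two, and in particular they span $\kb^3$. The functionals split according to the blocks $W_I \times W_J$ of $Z$. For $I \neq J$ we have $220$ functionals on a space of dimension $300$, and for $I=J$ we have $132$ on a space of dimension $165$. We must show that their common kernels have dimension at most $80$ and $33$ respectively.

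A block is an array of linear forms $Z_{ij}=v_i^TZv_j$, for $i \in I$ and $j \in J$, whose row and column sums vanish, and which is symmetric if $I=J$. It lies in the kernel precisely if $Z_{ij}$ is a multiple of $\det(p_i,p_j,\cdot)$ for $i \neq j$, and $Z_{ii}=0$. This leaves $121$ scalars if $I \neq J$ and $55$ if $I=J$. The sum of row or column $i$ vanishes at $p_i$, so the vanishing of the sums imposes $44$, respectively $22$, conditions.

A dependence among these conditions is a family of vectors $u_i \in \kb^3/\langle p_i \rangle$ with $\det(p_i,p_j,u_i+u_j)=0$ for $i \in I$ and $j \in J$. In terms of the linear forms $l_i:=\det(p_i,\cdot,u_i)$, this says that $l_i(p_j)=l_j(p_i)$. Both sets of points span $\kb^3$, so there is a bilinear form $\omega$ with $l_i=\omega(p_i,\cdot)$ for $i \in I$ and $l_j=\omega(\cdot,p_j)$ for $j \in J$. We have $\omega(p_i,p_i)=0$ for all $i \in I$, and hence $\omega$ is alternating. If $I=J$ it is also symmetric, and thus zero. The kernels therefore have dimension at most $121-44+3=80$ and $55-22=33$.
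\end{pf}

Suppose that $M$ is regular and singular at $p$, with $\deg p>L$ and $\ker M(p)=\langle v \rangle$. By Lemma \ref{lem-good}, the vectors that are not good for $p$ are zeros of a nonzero minor, a polynomial in $\lambda$ of degree at most $2m(s+2)q^m$. The $k$-span $\Lambda$ of the coordinates of $v''$ has more than $q^L$ elements by Lemma \ref{lem-regular}, and $m \leq 11L/20$. By the Schwartz--Zippel bound, all but a proportion $o(1)$ of the vectors in $\Lambda^s$ are good.

A random $s \times n$ matrix over $k$ sends $v''$ to a uniformly random element of $\Lambda^s$, and it has rank $s$ with probability $1-o(1)$. Hence, for at least half of all $g \in \mathrm{GL}_n(k)$, the first $s$ coordinates of $gv''$ form a good vector. Let $B$ be the set of these $s$ indices. The distribution of $M$ is invariant under $\mathrm{GL}_n(k)$, so at the cost of a factor $2$ we may assume that the restriction $v_B$ is good for $p$. We treat special and non-special $p$ separately, so that $m$ is fixed.

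Fix all entries of $M$ outside the block $B \times B$, and let $z$ be the coefficients of this block. For each $z$ for which such a pair $(p,v)$ exists, choose one. The $\nu-s$ rows outside $B$ do not involve $z$. They are linearly independent at $p$, because $v_B \neq 0$. Complete them by $s$ general constant rows over $\kb$ to a square matrix $M'$ that is invertible at all chosen $p$, and put
$$v(p,t):=\mathrm{adj}(M'(p)) \cdot (0,\ldots,0,1,t_1,\ldots,t_{s-1})^T.$$
Each chosen $v$ is proportional to $v(p,t)$ for some $t \in \kb^{s-1}$. Consider the $s+2$ polynomials
$$\bigl(M(p)\,v(p,t)\bigr)_j \ \ (j \in B), \qquad v(p,t)^TM_x(p)\,v(p,t), \qquad v(p,t)^TM_y(p)\,v(p,t).$$
They have degree at most $1$ in $z$ and at most $b:=9\nu$ in $p$. In $t$, the first $s$ have degree at most $1$ and the last two at most $2$. Their conjugates $f^{(i)}$, for $0 \leq i<m$, vanish at the chosen points. The gradients with respect to $z$ are independent there, since $v_B$ is good.

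Apply Lemma \ref{lem-bezout} with $e=s-1$, $\mu=q^{-m}$ and $\xi=q^{-m}/(bs)$. The proportion of $z$ in question is at most
$$(bs)^2\,q^{m(s+1)}\,q^{-m(s+2)}\prod_{j \geq 0}\bigl(1+q^{-j}(1+1/s)\bigr)^s(1+3q^{-j})^2=O(n^4q^{-m}\gamma^s),$$
where $\gamma:=\prod_{j \geq 0}(1+q^{-j}) \leq 2\exp(1/2)<3.3$. For non-special points we have $q^m \geq 3^{11s/10}>3.34^s$, so this is $o(1)$.

For special points $m=s$, and we add the equation $\Gamma(p)=0$. This multiplies the bound by $\xi\deg \Gamma \leq 4q^{-s/2}$. Since $q^{3/2}>5$, the result is again $o(1)$. This completes the proof of Lemma \ref{lem-large}, and with it the proofs of Theorems \ref{thm-main}, \ref{thm-theta} and \ref{thm-bertini}.

\end{document}
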